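\documentclass[11pt,reqno]{amsart}

\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{booktabs}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\Real}{Re}
\DeclareMathOperator{\Imag}{Im}
\newcommand{\D}{\mathbb D}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\Binf}{B_{\infty}}
\newcommand{\abs}[1]{\lvert#1\rvert}

\begin{document}

\title{A three-point lower bound for Landau's constant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that Landau's constant satisfies
\[
  L\geq\frac{3\sqrt2}{8}=0.5303\ldots,
\]
improving Wikstr\"om's bound $L>0.51$. Rademacher's conjectured value is
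$0.5432\ldots$. The proof examines the omitted values near a minimum point of
the hyperbolic density. A mean value inequality for Liouville's equation
controls three well separated omitted values, an explicit solution with two
cusps controls close pairs, and a walk in a Delaunay triangulation combines the
two. The numerical input consists of values of explicit functions of one
variable. We also adapt a deformation of Zhang to show that the locally
univalent Bloch constant is strictly smaller than Rademacher's value.
\end{abstract}

\maketitle

\section{Introduction}

For $f$ holomorphic on the unit disc $\D$, write $\lambda(f)$ for the inradius
of $f(\D)$, and $r(f)$ for the supremum of the radii of discs carrying an
inverse branch of $f$. Landau's constant and the locally univalent Bloch
constant are
\[
  L=\inf\{\lambda(f):f'(0)=1\},\qquad
  \Binf=\inf\{r(f):f'(0)=1,\ f\text{ locally univalent}\}.
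\]
Passing to universal covering maps shows that $\Binf\leq L$.

Ahlfors~\cite{Ahlfors} obtained $L\geq1/2$ from an ultrahyperbolic metric that
depends only on the nearest omitted value. Small explicit gains are due to
Yanagihara~\cite{Yanagihara} and to Chen and Shiba~\cite{ChenShiba}, who
reached $1/2+2\cdot10^{-8}$. The best previous bound is Wikstr\"om's
$L\geq\Binf>0.51$~\cite{Wikstrom}. It rests on certified linear programs for
the Taylor coefficients of $\log f'$, and experiments with that method are
reported there to stall near $0.52$.

In the other direction, Rademacher~\cite{Rademacher} used the universal
covering of the complement of a triangular lattice to show that
\[
  L\leq L_0:=\frac{\Gamma(1/3)\Gamma(5/6)}{\Gamma(1/6)}=0.5432589\ldots,
\]
and he conjectured equality. Baernstein and Vinson~\cite{BV} proved local
minimality results for this configuration. The corresponding conjecture of
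Ahlfors and Grunsky for Bloch's constant was recently disproved by
Zhang~\cite{Zhang}.

We work in the image plane with the logarithm $w$ of the hyperbolic density,
which solves $\Delta w=e^{2w}$. Each omitted value forces $w$ to be large near
it, while the averages of $w$ about a minimum point are limited by the
equation. Several omitted values therefore have to share one budget. This joint
constraint replaces the direction-by-direction estimates
of~\cite{ChenShiba,Wikstrom}. We apply it to the vertices of a Delaunay
triangle. Triangulations by maximal discs were used for the spherical Bloch
problem by Bonk and Eremenko~\cite{BE}, and for other problems with an inradius
constraint by Bucur, Buttazzo and de Villeroch\'e~\cite{BBV}.

\begin{theorem}\label{thm:main}
Landau's constant satisfies
\[
  L\geq\frac{3\sqrt2}{8}=0.53033\ldots.
\]
\end{theorem}

This shortens the interval known to contain $L$ from length $0.0333$ to
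$0.0130$. We do not prove Rademacher's conjecture, nor do we improve the lower
bound for $\Binf$. The sharpest conceivable form of the result
of~\cite{Wikstrom} would be $\Binf=L=L_0$, and this turns out to be false.

\begin{theorem}\label{thm:upper}
The locally univalent Bloch constant satisfies $\Binf<L_0$.
\end{theorem}

The proof of Theorem~\ref{thm:upper} transfers Zhang's argument~\cite{Zhang}
from simple to logarithmic branch points. It shows that a proof of
Rademacher's conjecture must distinguish plane domains from general unbranched
surfaces over the plane.

\subsection*{Plan of the proof}

Theorem~\ref{thm:main} is proved by contradiction.

\begin{enumerate}
\item[(i)] \emph{Normalization} (Section~\ref{sec:norm}). A counterexample
gives a solution $w\geq w(0)=0$ and a discrete set $P$ of omitted values whose
Delaunay triangles have circumradius at most $\sqrt{9/8}$.

\item[(ii)] \emph{Separated triples} (Section~\ref{sec:mean}). Three points of
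$P$ at mutual distances at least $1$ cannot all be close to the origin.

\item[(iii)] \emph{Close pairs} (Section~\ref{sec:pair}). The midpoint of two
nearby points of $P$ keeps an explicit distance from the origin.

\item[(iv)] \emph{Central triangles} (Section~\ref{sec:central}). By (ii)
and~(iii), a Delaunay triangle that contains the origin, or nearly does so, has
a side shorter than $1/4$.

\item[(v)] \emph{The walk} (Section~\ref{sec:walk}). By (iii) and~(iv), a row
of such thin triangles can always be extended, although only finitely many of
them exist.
\end{enumerate}

Theorem~\ref{thm:upper} is proved in Section~\ref{sec:upper}, independently of
the rest.

\section{Normalization and pointwise bounds}\label{sec:norm}

Throughout, $R=\sqrt{9/8}=1.06066\ldots$, so that Theorem~\ref{thm:main} reads
$L\geq R/2$. Hyperbolic metrics have curvature $-1$.

\begin{lemma}\label{lem:reduction}
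If $L<R/2$, there are a bounded domain $\Omega\ni0$ and a locally finite set
$P\subset\C\setminus\overline\Omega$ such that
\begin{enumerate}
\item[\textup{(a)}] the hyperbolic metric $e^{w}\abs{dz}$ of $\Omega$ satisfies
$w\geq w(0)=0$;
\item[\textup{(b)}] every closed disc of radius $R$ meets $P$;
\item[\textup{(c)}] no four points of $P$ lie on a circle, and no three points
of $P\cup\{0\}$ on a line.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $f$ with $f'(0)=1$ and $t<1$ with $\lambda(f)<tR/2$, and let
$\Omega=f(t\D)$. The hyperbolic density of $\Omega$ tends to infinity at the
boundary. It therefore attains its minimum $m$ at some $z_0$, and $m\leq2/t$ by
Schwarz--Pick. The change of variable $z\mapsto m(z-z_0)$ gives~(a). Values
omitted by $f$ lie outside $\overline\Omega$, so every point of the plane is
now within distance $2\lambda(f)/t<R$ of the open set
$\C\setminus\overline\Omega$. Choose one generic point of this set in each
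square of a sufficiently fine grid that meets it.
\end{proof}

Until the end of Section~\ref{sec:walk} we fix such $\Omega$ and $P$. We put
$w=+\infty$ outside $\Omega$, so that $w:\C\to[0,\infty]$ is continuous. Define
\[
  W(d)=-\log\bigl(d(1-\log d)\bigr)\quad(0<d\leq1),\qquad W(d)=0\quad(d\geq1),
\]
and $N=e^{2W}-1$. Write $W_p(z)=W(\abs{z-p})$ and $N_p(z)=N(\abs{z-p})$, and
let $D_p$ be the open unit disc about $p$. Away from $p$ the gradient of $W_p$
is locally Lipschitz, and
\begin{equation}\label{eq:Wp}
  \Delta W_p=\mathbf 1_{D_p}+N_p .
\end{equation}
In particular $\Delta W_p=e^{2W_p}$ on $D_p\setminus\{p\}$. Part (a) of the
next lemma is Ahlfors' argument, and part (b) restates a theorem of Liu and
Minda.

\begin{lemma}\label{lem:one}
\textup{(a)} For $p\in P$ we have $w\geq W_p$; in particular $\abs p\geq1$.

\textup{(b)} We have $\D\subset\Omega$, and $w(z)\leq W(1-\abs z)$ for
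$z\in\D$.
\end{lemma}

\begin{proof}
(a) Otherwise $w-W_p$ has a negative minimum in $\Omega$. At that point
$W_p>w\geq0$, so $\Delta(w-W_p)=e^{2w}-e^{2W_p}<0$, which is impossible.

(b) Let $2g:\D\to\Omega$ be the universal covering with $g(0)=0$ and $g'(0)=1$.
Then $(1-\abs\zeta^2)\abs{g'(\zeta)}=e^{-w(2g(\zeta))}\leq1$. For locally
univalent $g$ so normalized, \cite[Theorem~1(a)]{LiuMinda} states that
\[
  \abs{g'(\zeta)}\geq(1-\abs\zeta)^{-2}e^{-t},\qquad
  t=\frac{2\abs\zeta}{1-\abs\zeta}.
\]
Suppose that $\abs z<1$ and $[0,z]\subset\Omega$, and let $\zeta$ be the
endpoint of the lift of this segment starting at $0$. Integration along the
lift gives $\abs z\geq1-e^{-t}$. Also $e^{-w(z)}\geq(1+t)e^{-t}$, so
$w(z)\leq W(e^{-t})\leq W(1-\abs z)$. This bound prevents a radius of $\D$ from
meeting $\partial\Omega$.
\end{proof}

The lower bounds in (a) can be added when the points are far enough apart. To
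see this, we use the decreasing function
\[
  n(d)=\frac{(1-d)(2+5d)}{7d},\qquad 0<d\leq1 .
\]

\begin{lemma}[additivity]\label{lem:add}
If $d_1,d_2\in(0,1]$ and $d_1+d_2\geq1$, then
\begin{equation}\label{eq:NN}
  N(d_1)N(d_2)\leq n\Bigl(\frac{d_1+d_2}2\Bigr)^4<1 .
\end{equation}
Consequently $w\geq W_p+W_q$ whenever $p,q\in P$ and $\abs{p-q}\geq1$.
\end{lemma}

\begin{proof}
We first show that $N\leq n^2$. Put $\xi=(1-d)/(1+d)$. Since
$-\log d\geq2\xi+\frac23\xi^3$, it suffices that
\[
 \bigl(1+2\xi+\tfrac23\xi^3\bigr)^2
 \bigl((1-\xi^2)^2+4\xi^2(1-\tfrac37\xi)^2\bigr)-(1+\xi)^4\geq0
\]
on $[0,1]$. Expanding and rounding down, the left side is at least $\xi^3$
times
\[
 1.9-2.4\xi-4.2\xi^2
 +\xi^3\bigl(8.14-6.83\xi+\xi^2(5.51-1.53\xi+0.77\xi^2)\bigr).
\]
The inner quadratic exceeds $4.7$, so the large bracket exceeds $5.6$. The
cubic $1.9-2.4\xi-4.2\xi^2+5.6\xi^3$ has minimum $0.08\ldots$ on $[0,1]$.

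For fixed $d_1+d_2\geq1$, both $(2+5d_1)(2+5d_2)$ and
\[
 \frac{(1-d_1)(1-d_2)}{d_1d_2}=1-\frac{d_1+d_2-1}{d_1d_2}
\]
are largest at $d_1=d_2$. As $n(1/2)=9/14$, this proves~\eqref{eq:NN}.

Suppose that $w-W_p-W_q$ has a negative minimum. By Lemma~\ref{lem:one}(a) it
is attained in $D_p\cap D_q$. There~\eqref{eq:NN} gives
\[
  \Delta(W_p+W_q)=2+N_p+N_q\geq(1+N_p)(1+N_q)=e^{2(W_p+W_q)},
\]
and we obtain the same contradiction as before.
\end{proof}

To pass from finitely many values of a function to an interval, we shall use
the following \emph{chord estimate}: if $\varphi''\leq K$ on an interval of
length $\ell$, where $K\geq0$, then $\varphi$ is at least the smaller of its
endpoint values minus $K\ell^2/8$.

\section{A mean value inequality for three omitted values}\label{sec:mean}

Put $s=39/40$. Let $\sigma$ be the probability measure on $[0,s]$ with density
$3/5$ and an atom of mass $83/200$ at $s$. For $0<r<s$ define
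\begin{align*}
 G_0(r)&=\int_{\tau>r}\log\frac\tau r\,d\sigma(\tau)
        =\log\frac sr-\frac35(s-r),\\
 G_1(r)&=\int_{\tau>r}\frac12\Bigl(\frac\tau r-\frac r\tau\Bigr)d\sigma(\tau)
        =\frac{283}{780}\,\frac{s^2-r^2}{r}-\frac3{10}\,r\log\frac sr ,
\end{align*}
and let both vanish for $r\geq s$. They are non-increasing, and
$0\leq G_0\leq G_1$. We also regard them as radial functions of
$z=re^{i\theta}$. The measure $\sigma$ is chosen so that its density absorbs
the nonlinear term of Liouville's equation.

\begin{lemma}\label{lem:absorb}
For $0<r<s$ we have $r\bigl(G_0(r)+G_1(r)\bigr)e^{2W(1-r)}\leq3/5$.
\end{lemma}

\begin{proof}
Let $E(r)=\frac35e^{-2W(1-r)}-r(G_0+G_1)$. For $r\leq0.1$ the first term
exceeds $0.59$, while $rG_0<0.18$ and $rG_1<0.35$. On $[0.1,s]$, with
$t=-\log(1-r)$,
\[
  E''(r)=\tfrac65(t^2-t-1)+\frac1r+\tfrac35\log\frac sr-\tfrac{268}{195}<11 .
\]
We have $E>0.014$ at $r=0.1,0.2,\ldots,0.8$, and $E>0.0015$ at
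$r=0.825,0.85,\ldots,0.975$. The chord estimate gives $E>0$.
\end{proof}

Let $\kappa=3/\!\int G_0\,dA=3.2935\ldots$, and for $\rho\geq1$ put
\begin{align*}
 M_0(\rho)&=\kappa\int_{D_\rho}G_0\,dA
   =2\kappa\int_{\rho-1}^sG_0(r)\,\phi(r)\,r\,dr,\\
 M_1(\rho)&=\kappa\int_{D_\rho}G_1\cos\theta\,dA
   =2\kappa\int_{\rho-1}^sG_1(r)\sin\phi(r)\,r\,dr,
\end{align*}
where $\phi(r)=\arccos\bigl((r^2+\rho^2-1)/(2r\rho)\bigr)$.

\begin{proposition}\label{prop:mean}
Let $p_j=\rho_je^{i\theta_j}$, $j=1,2,3$, be points of $P$ at mutual distances
at least $1$ whose discs $D_{p_j}$ have no common point. Then, for
$0\leq b\leq1$,
\begin{equation}\label{eq:mean}
 \sum_{j}\bigl(M_0(\rho_j)+b\cos\theta_j\,M_1(\rho_j)\bigr)
 \leq3+\kappa\sum_{j<l}\int(G_0+G_1)N_{p_j}N_{p_l}\,dA .
\end{equation}
\end{proposition}

\begin{proof}
Let $v=\sum_jW_{p_j}$ and $h=w-v$. At each point at most two terms of $v$ are
non-zero, so $h\geq0$ by Lemma~\ref{lem:add}. Since $h(0)=0$, also
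$\nabla h(0)=0$. For $0<\tau\leq s$, Green's formula therefore gives
\begin{align*}
 \int_0^{2\pi}h(\tau e^{i\theta})\,d\theta
  &=\int_{r<\tau}\log\frac\tau r\,\Delta h\,dA,\\
 \int_0^{2\pi}h(\tau e^{i\theta})\cos\theta\,d\theta
  &=\int_{r<\tau}\frac12\Bigl(\frac\tau r-\frac r\tau\Bigr)\cos\theta\,
   \Delta h\,dA .
\end{align*}
Put $k=1+b\cos\theta\geq0$ and $G=G_0+bG_1\cos\theta$. Integrating against
$\sigma$ and discarding the non-negative contribution of the atom, we obtain
\begin{equation}\label{eq:green}
  \int G\,\Delta h\,dA\geq\frac35\int_{r<s}\frac{kh}r\,dA .
\end{equation}
By~\eqref{eq:Wp} and $e^{2v}=\prod_j(1+N_{p_j})$,
\[
 \Delta h=1-\sum_j\mathbf 1_{D_{p_j}}+\sum_{j<l}N_{p_j}N_{p_l}
          +\bigl(e^{2w}-e^{2v}\bigr).
\]
The last bracket lies between $0$ and $2e^{2W(1-r)}h$, by
Lemma~\ref{lem:one}(b). Moreover $G\leq\frac12(G_0+G_1)k$, because
$G_0\leq G_1$. By Lemma~\ref{lem:absorb}, the integral of $G$ times this
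bracket is at most the right side of~\eqref{eq:green}. Hence
\[
 \sum_j\int_{D_{p_j}}G\,dA\leq\int G\,dA+\sum_{j<l}\int G\,N_{p_j}N_{p_l}\,dA .
\]
Multiplying by $\kappa$ and using $G\leq G_0+G_1$ gives~\eqref{eq:mean}.
\end{proof}

We replace $M_0$ and $M_1$ by the polynomial
\[
  M(\rho)=0.628\,(2.2-\rho)^4 .
\]

\begin{table}[ht]
\centering\small
\caption{The functions $M_0$ and $M_1$, to within $2\cdot10^{-4}$.}
\label{tab:M}
\setlength{\tabcolsep}{4pt}
\begin{tabular}{lcccccccccc}
\toprule
$\rho$&1&1.05&1.1&1.15&1.2&1.25&1.3&1.35&1.4&1.45\\
\midrule
$M_0$&1.3070&1.1019&0.9236&0.7687&0.6346&0.5189&0.4196&0.3349&0.2632&0.2031\\
$M_1$&1.2462&1.0518&0.8825&0.7354&0.6080&0.4980&0.4034&0.3227&0.2542&0.1966\\
\bottomrule
\end{tabular}
\end{table}

\begin{lemma}\label{lem:M}
For $1\leq\rho\leq1.45$ and $-1/4\leq\beta\leq1$,
\[
  M_0(\rho)+\beta M_1(\rho)\geq(1+0.955\beta)\,M(\rho).
\]
\end{lemma}

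\begin{proof}
It suffices to treat $\beta=-1/4$ and $\beta=1$. Let dots denote derivatives
with respect to $\log\rho$. Away from the origin, the Laplacians of $G_0$ and
$G_1\cos\theta$ are the measures $d\sigma(r)\,d\theta$ and
$\cos\theta\,d\sigma(r)\,d\theta$. Convolution with $\mathbf 1_\D$ therefore
gives
\[
 \ddot M_0=2\kappa\rho^2\int_{r>\rho-1}\phi\,d\sigma,\qquad
 \ddot M_1=M_1+2\kappa\rho^2\int_{r>\rho-1}\sin\phi\,d\sigma .
\]
In particular $M_1$ is convex in $\log\rho$, so $M_1<1.25$ by
Table~\ref{tab:M}. Now $\frac2\pi\phi\leq\sin\phi\leq1/\rho$, and
$\rho\,\sigma([\rho-1,s])=\rho(1.6-0.6\rho)\leq16/15$. Hence $\ddot M_0<11.1$
and $0\leq\ddot M_1<8.3$, whereas $\ddot M>6.5$.

For both values of $\beta$, the difference of the two sides thus has second
derivative less than $7$. It exceeds $0.0024$ at the points of
Table~\ref{tab:M}, and the chord estimate loses at most
$7(\log1.05)^2/8<0.0021$.
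\end{proof}

\section{A comparison metric for two omitted values}\label{sec:pair}

Two nearby omitted values keep the minimum of $w$ farther away than either does
alone. We measure this with an exact solution of Liouville's equation, a
hyperbolic counterpart of C.~Neumann's oval in the theory of quadrature
domains.

For $\mu>0$ put $S=\sqrt{1+\mu^2}$ and $\gamma=S-1$, and define
\[
 a(\mu)=\int_0^\infty(\mu\cosh\xi+\gamma)e^{-\mu\cosh\xi}\,d\xi,\qquad
 y(\mu)=\int_0^{\pi/2}(\mu\cos\eta+\gamma)e^{-\mu\cos\eta}\,d\eta .
\]

\begin{proposition}\label{prop:pair}
If $p,q\in P$ and $\abs{p-q}=2a(\mu)$, then $\abs{p+q}\geq2y(\mu)$.
\end{proposition}

\begin{proof}
On the strip $\Sigma=\{\zeta=\xi+i\eta:\abs\eta\leq\pi/2\}$ put
\[
 F(\zeta)=\int_0^\zeta(\mu\cosh u+\gamma)e^{-\mu\cosh u}\,du,\qquad
 t=\mu\cosh\xi\cos\eta,
\]
\[
 V=1+t+\gamma\cos^2\eta,\qquad U=t-\log V .
\]
Using $\mu^2=\gamma^2+2\gamma$ one finds
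$\abs{\nabla V}^2-V\Delta V=\abs{\mu\cosh\zeta+\gamma}^2$, that is,
\begin{equation}\label{eq:model}
  \Delta U=\abs{F'}^2e^{2U}.
\end{equation}
We have $U=0$ on $\partial\Sigma$, and $U>0$ inside because
$t^2/2>\gamma\cos^2\eta$. With $T=\mu\cosh\zeta$, so that $\Real T=t\geq0$,
\begin{equation}\label{eq:cusp}
 a(\mu)-F(\zeta)
 =e^{-T}\int_0^\infty\frac{T+u+\gamma}{\sqrt{(T+u)^2-\mu^2}}\,e^{-u}\,du
 =(1+o(1))e^{-T}
\end{equation}
as $\xi\to+\infty$, uniformly in $\eta$. The function $F$ is odd.

For the rest of this proof, choose Euclidean coordinates in which
$p,q=\pm a(\mu)$. We claim that $w(z)\geq U(\zeta)$ on the closed set
\[
 \mathcal R=\{(\zeta,z)\in\Sigma\times\C:\
   \abs z=\abs{F(\zeta)},\ \abs{\Real z}\geq\abs{\Real F(\zeta)}\}.
\]
(Comparing along circular arcs is a simple substitute for circular
symmetrization; compare Weitsman~\cite{Weitsman}.) If
$(\zeta,z)\in\mathcal R$, then $z$ is at least as close to $\{p,q\}$ as
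$F(\zeta)$ is. Since $t\mapsto W(e^{-t})$ is $1$-Lipschitz,
Lemma~\ref{lem:one}(a) and~\eqref{eq:cusp} give
\[
 w(z)\geq t-\log(1+t)-o(1)\geq U(\zeta)-o(1)\qquad(\abs\xi\to\infty).
\]
So if the claim fails, $w(z)-U(\zeta)$ attains a negative minimum on
$\mathcal R$, at a point $(\zeta_0,z_0)$ with $\zeta_0$ interior to $\Sigma$
and $z_0\in\Omega$.

There is a linear isometry $J$ of $\R^2$ with $JF(\zeta_0)=z_0$ and
$(\zeta,JF(\zeta))\in\mathcal R$ for all $\zeta$ near $\zeta_0$. Indeed, if
$\abs{\Real z_0}>\abs{\Real F(\zeta_0)}$ we take a rotation, and otherwise one
of the maps $z\mapsto\pm z,\pm\bar z$. Then $w\circ J\circ F-U$ has a local
minimum at $\zeta_0$. But by~\eqref{eq:model} its Laplacian there is
$\abs{F'}^2(e^{2w}-e^{2U})$, which is negative since $F'$ has no zero in
$\Sigma$. This proves the claim.

As $\eta$ runs through $[0,\pi/2)$, the point $F(i\eta)$ runs through
$[0,iy(\mu))$. The claim thus gives $w>0$ on the open disc of radius $y(\mu)$
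about the midpoint of $p$ and $q$. The minimum point of $w$ lies outside this
disc.
\end{proof}

\begin{table}[ht]
\centering
\caption{The functions $a$ and $y$, to within $10^{-4}$.}\label{tab:Y}
\begin{tabular}{lcccc}
\toprule
$\mu$&3.5&2.5&1.75&1.25\\
\midrule
$a(\mu)$&0.1296&0.2903&0.4999&0.6814\\
$y(\mu)$&1.1499&1.1646&1.0937&0.9491\\
\bottomrule
\end{tabular}
\end{table}

\begin{lemma}\label{lem:Y}
The function $a(\mu)$ decreases strictly to $0$. The function $Y$ defined by
$Y(a(\mu))=y(\mu)$ and $Y(0)=1$ is concave, and
\begin{equation}\label{eq:Y}
 Y(a)\geq\begin{cases}
  1+1.15a,&0\leq a\leq1/8,\\
  1.127+a/8,&1/8\leq a\leq0.29,\\
  1.26-a/3,&0.29\leq a\leq1/2,\\
  1.493-0.8a,&1/2\leq a\leq0.68 .
 \end{cases}
\end{equation}
\end{lemma}

\begin{proof}
We have $a=\mu K_1+\gamma K_0$ and $y=\mu C_1+\gamma C_0$, where $K_j(\mu)$ are
the modified Bessel functions and
$C_j=\int_0^{\pi/2}\cos^j\eta\,e^{-\mu\cos\eta}d\eta$. The relations
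\[
 K_0'=-K_1,\quad K_1'=-K_0-\frac{K_1}\mu,\qquad
 C_0'=-C_1,\quad C_1'=-C_0+\frac{1-C_1}\mu
\]
give
\[
 a'=-\gamma\Bigl(K_1+\frac\mu SK_0\Bigr)<0,\qquad
 y'=1-\gamma\Bigl(C_1+\frac\mu SC_0\Bigr).
\]
As $\mu\to\infty$ we have $a\to0$, $a/a'\to-1$, $y\to1$ and $y'\to0$. A second
differentiation gives $a''=Aa'+Qa$ and $y''=Ay'+Q(y-I_*)$, where
\[
 A=\frac{2S+1}{\mu S^2},\qquad Q=\frac{S^2-S+1}{S^2},\qquad
 I_*=\frac S\mu+\frac{S+1}{\mu(S^2-S+1)} .
\]
Note that $I_*$ decreases in $\mu$. With $I=y-ay'/a'$ we obtain
\[
  \Bigl(\frac{y'}{a'}\Bigr)'=\frac Q{a'}(I-I_*),\qquad
  I'=\frac{aQ}{\abs{a'}}(I-I_*).
\]
If $I>I_*$ at some point, then $I-I_*$ grows exponentially from there on,
contradicting $I\to1$. Hence $I\leq I_*$. So the slope $y'/a'$ is
non-decreasing in $\mu$, which means that $Y$ is concave. Linear interpolation
between $(0,1)$ and the points of Table~\ref{tab:Y} gives~\eqref{eq:Y}.
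\end{proof}

\section{Central triangles}\label{sec:central}

The Delaunay triangles of $P$ are the triangles with vertices in $P$ whose open
circumdiscs miss $P$. By Lemma~\ref{lem:reduction} they form a locally finite
triangulation of the plane, and their circumradii are at most $R$.

\begin{definition}
The \emph{defect} $\psi$ of an edge $[p,q]$ is $\pi$ minus the angle that it
subtends at the origin. The edge is \emph{balanced} if
\[
  \psi\leq\tfrac12\qquad\text{and}\qquad1.15\,\psi\leq\abs p+\abs q-2 .
\]
A Delaunay triangle is \emph{central} if it contains the origin or has a
balanced side.
\end{definition}

Projection onto the line perpendicular to the bisector of the subtended angle
shows that every Delaunay edge satisfies
\begin{equation}\label{eq:edge}
  (\abs p+\abs q)\cos(\psi/2)\leq\abs{p-q}\leq2R .
\end{equation}
For a balanced edge this gives $(2+1.15\psi)\cos(\psi/2)\leq\abs{p-q}\leq2R$,
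and therefore
\begin{equation}\label{eq:balanced}
  \psi<\tfrac18,\qquad\abs p+\abs q<2.13,\qquad\abs{p-q}\geq2 .
\end{equation}

In this section $T$ is a central triangle with vertices $p_j=\rho_je_j$, where
$\abs{e_j}=1$. Let $c$ be its circumcentre and $\varrho\leq R$ its
circumradius, and put $x=\abs c$. The equation $\abs{p_j-c}=\varrho$ reads
\begin{equation}\label{eq:circle}
  2\langle c,e_j\rangle=\rho_j-\frac{\varrho^2-x^2}{\rho_j}.
\end{equation}

\begin{lemma}\label{lem:central}
We have $x^2\leq1/8$, and the vertices can be numbered so that
\begin{equation}\label{eq:near}
  \rho_1+\rho_2-2\leq u(x):=\frac{1/8-x^2}{1-x}.
\end{equation}
The discs $D_{p_j}$ have no common point. One side of $T$ has length at least
$\sqrt3$, and at most one side is shorter than $1.36$.
\end{lemma}

\begin{proof}
By~\eqref{eq:circle},
\[
  \rho_1\rho_2-(\varrho^2-x^2)
  =\frac{2\rho_1\rho_2}{\rho_1+\rho_2}\,\langle c,e_1+e_2\rangle .
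\]
Put $\delta=\rho_1+\rho_2-2\geq0$. If $0\in T$, number the vertices so that
$-c$ lies in the convex cone spanned by $e_1$ and $e_2$. The right side is then
at most $0$, which gives $x<1$. Otherwise let $[p_1,p_2]$ be balanced. Then
$\abs{e_1+e_2}\leq\psi$, so by~\eqref{eq:balanced} the right side is at most
$1.07x\psi\leq x\delta$. As $\rho_1\rho_2\geq1+\delta$, in both cases
\[
  (1-x)\delta\leq\tfrac18-x^2 .
\]
In the second case $\delta<0.13$, so this also forces $x<1$. Hence
$x^2\leq1/8$, and~\eqref{eq:near} holds.

If $0\in T$, some side subtends an angle at least $2\pi/3$ and so has length at
least $\sqrt3$. A common point $z$ of the discs would satisfy
$\langle z,p_j\rangle>0$ for all $j$, which is impossible. If $T$ has a
balanced side, both conclusions follow from~\eqref{eq:balanced}.

Finally, two sides shorter than $1.36$ would place $T$ in a sector with vertex
$0$ and opening $4\arcsin0.68<\pi-1/8$. Then $T$ would not be central.
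\end{proof}

\begin{lemma}\label{lem:gap}
No side of $T$ has length in $[1/4,1]$.
\end{lemma}

\begin{proof}
Since $u(x)=1+x-\frac7{8(1-x)}$, the inequality of arithmetic and geometric
means gives
\begin{equation}\label{eq:amgm}
  u(x)+\tau x\leq2+\tau-\sqrt{\tfrac72(1+\tau)}\qquad(\tau\geq0).
\end{equation}
In particular $u<0.13$. Let $[p,q]$ be a side of length $2a\in[1/4,1]$. One of
its endpoints, say $p$, is $p_1$ or $p_2$, so
$\abs p^2\leq(1+u)^2\leq1+2.13u$. Also
$\abs q^2-\abs p^2=2\langle c,q-p\rangle\leq4ax$. By
Proposition~\ref{prop:pair},
\[
 Y(a)^2+a^2\leq\frac{\abs p^2+\abs q^2}2\leq1+2.13\,u(x)+2ax\leq1.255+0.35a .
\]
The last inequality follows from~\eqref{eq:amgm} for $a=1/8$ and $a=1/2$, and
by linearity in between. It implies $Y(a)<1.134$, which
contradicts~\eqref{eq:Y} if $a\leq0.29$. If $a\geq0.29$, then~\eqref{eq:Y}
gives $\frac{10}9a^2-1.19a+0.3326\leq0$. This is impossible, as the
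discriminant is negative.
\end{proof}

\begin{lemma}\label{lem:lens}
If all sides of $T$ have length at least $1$, the right side
of~\eqref{eq:mean} is less than $3.035$.
\end{lemma}

\begin{proof}
Consider a side $[p,q]$ of length $2a<2$; longer sides contribute nothing. Put
$\eta_0=\sqrt{1-a^2}$. Let $H$ be the distance from $0$ to the line $pq$, and
$\ell$ the distance from $0$ to the perpendicular bisector of $[p,q]$. The
bisector contains $c$, so $\ell^2\leq1/8$. As $\abs p,\abs q\geq1$, we have
$H^2\geq1-(a-\ell)^2\geq\eta_0^2$. If $a\leq0.68$, then~\eqref{eq:Y} gives
$Y(a)^2+a^2\geq1.36$, and Proposition~\ref{prop:pair} yields the better bound
\[
  H^2\geq Y(a)^2-\ell^2\geq\eta_0^2+0.235\geq(\eta_0+0.12)^2 .
\]

Suppose that $H\geq\eta_0+\varepsilon$. Slice the lens $D_p\cap D_q$ parallel
to $[p,q]$, at depth $v\in[0,2\eta_0]$ from the tip facing the origin, and put
$Z=2\eta_0v-v^2$. The slice has length $2(\sqrt{a^2+Z}-a)$. On it we have
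$\abs z\geq v+\varepsilon$ and $\abs{z-p}+\abs{z-q}\geq2\sqrt{1-Z}$.
By~\eqref{eq:NN}, the side contributes at most
\[
 \Lambda(a,\varepsilon)=2\kappa\int_0^{2\eta_0}(G_0+G_1)(v+\varepsilon)\,
   \bigl(\sqrt{a^2+Z}-a\bigr)\,n\bigl(\sqrt{1-Z}\bigr)^4\,dv .
\]
This decreases in $a$, since $\eta_0$ and $Z$ do. We have
\[
 \Lambda(0.5,0.12)\approx0.0261,\qquad\Lambda(0.68,0)\approx0.0066,\qquad
 \Lambda(0.86,0)<0.001 .
\]
By Lemma~\ref{lem:central}, the three sides, in increasing order of length,
contribute less than $0.027$, $0.007$ and $0.001$.
\end{proof}

\begin{proposition}\label{prop:short}
Every central triangle has a side shorter than $1/4$.
\end{proposition}

\begin{proof}
Otherwise all sides of $T$ are longer than $1$, by Lemma~\ref{lem:gap}. Rotate
so that $c=x$, and put
\[
 \nu=\frac74+\frac x2\quad(x\leq\tfrac14),\qquad
 \nu=\frac{0.955}{2x}\quad(x>\tfrac14).
\]
We apply Proposition~\ref{prop:mean} with $b=2\nu x/0.955\leq1$.
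By~\eqref{eq:circle},
\[
 0.955\,b\cos\theta_j\geq\nu\Bigl(\rho_j-\frac{9/8-x^2}{\rho_j}\Bigr)
 \geq-\nu\bigl(\tfrac18-x^2\bigr)>-0.23 .
\]
Also $1\leq\rho_j\leq R+x\leq\sqrt2$. Thus Lemmas~\ref{lem:M}
and~\ref{lem:lens} give
\begin{equation}\label{eq:budget}
 \sum_j\varphi(\rho_j)<3.035,\qquad\text{where }
 \varphi(\rho)=M(\rho)\Bigl(1+\nu\Bigl(\rho-\frac{9/8-x^2}\rho\Bigr)\Bigr).
\end{equation}
The function $\varphi$ is positive and logarithmically concave on $[1,2]$. By
\eqref{eq:near},
\[
 \varphi(\rho_1)\varphi(\rho_2)\geq\varphi(1)\varphi(\rho_1+\rho_2-1)
 \geq\varphi(1)\min\{\varphi(1),\varphi(1+u(x))\}.
\]
The sum in~\eqref{eq:budget} is therefore at least
\[
 \Phi(x)=2\sqrt{\varphi(1)\min\{\varphi(1),\varphi(1+u(x))\}}
         +\min\{\varphi(1),\varphi(R+x)\}.
\]
This elementary function of $x$ has the following values, truncated downward.
\[
\begin{array}{c|cccccc|ccc}
 x&0&0.05&0.1&0.15&0.2&0.25&0.25^+&0.3&\sqrt{1/8}\\ \hline
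 \Phi&3.052&3.057&3.061&3.048&3.045&3.060&3.061&3.049&3.072
\end{array}
\]
On each of the intervals $[0,1/4]$ and $(1/4,\sqrt{1/8}\,]$, the function
$\Phi$ is the minimum of four smooth functions. Their second derivatives are
less than $20$ on the first interval and less than $30$ on the second. The
chord estimate gives $\Phi>3.038$ throughout, contradicting~\eqref{eq:budget}.
\end{proof}

\section{A walk through thin triangles}\label{sec:walk}

A \emph{frame} is a pair of oriented Delaunay edges, one from $q^+$ to $p^+$
and one from $p^-$ to $q^-$, each having the origin on its left. We denote
their defects by $\psi^+$ and $\psi^-$, and put
\[
  \alpha=\tfrac12\abs{p^+-p^-},\qquad\alpha'=\tfrac12\abs{q^+-q^-}.
\]

\begin{lemma}\label{lem:frame}
Suppose that a frame satisfies $\max(\alpha,\alpha')\leq1/4$,
$\min(\alpha,\alpha')\leq1/8$ and $\psi^++\psi^-\leq1$. Then
$\max(\alpha,\alpha')<1/8$ and $\psi^++\psi^-\leq1/2$, and one of its two edges
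is balanced.
\end{lemma}

\begin{proof}
By Proposition~\ref{prop:pair}, the midpoint of $[p^+,p^-]$ has modulus at
least $Y(\alpha)\geq1$; for $\alpha=0$ this is Lemma~\ref{lem:one}(a). So this
segment subtends an angle at most $2\arctan\alpha\leq2\alpha$. The same holds
for $[q^+,q^-]$ with $\alpha'$. By the orientation of the edges,
\[
 \psi^++\psi^-\equiv\arg(p^-/p^+)+\arg(q^+/q^-)\pmod{2\pi}.
\]
Both sides are at most $1$ in absolute value, so they are equal, and
\begin{equation}\label{eq:defects}
  \psi^++\psi^-\leq2(\alpha+\alpha').
\end{equation}
By Proposition~\ref{prop:pair}, \eqref{eq:edge} and the convexity of $\sec$,
\begin{equation}\label{eq:frame}
 Y(\alpha)+Y(\alpha')\leq\frac12\sum_\pm\bigl(\abs{p^\pm}+\abs{q^\pm}\bigr)
 \leq R\sum_\pm\sec\frac{\psi^\pm}2\leq R\bigl(1+\sec(\alpha+\alpha')\bigr).
\end{equation}

Assume without loss of generality that $\alpha'\leq\alpha$, and suppose that
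$\alpha\geq1/8$. We have $Y(\alpha')\geq1+\alpha'/2$ and
$R\sec(\alpha+\alpha')\leq R\sec\alpha+\alpha'/2$. Hence~\eqref{eq:Y}
and~\eqref{eq:frame} give
\[
  2.127+\alpha/8\leq R(1+\sec\alpha).
\]
The right side is less than $2.130$ at $\alpha=1/8$ and less than $2.156$ at
$\alpha=1/4$. So the inequality fails at both points, and by convexity between
them. Thus $\alpha<1/8$, and $\psi^++\psi^-\leq1/2$ by~\eqref{eq:defects}.

Now~\eqref{eq:defects}, \eqref{eq:Y} and~\eqref{eq:frame} give
\[
 1.15(\psi^++\psi^-)\leq2\bigl(Y(\alpha)+Y(\alpha')-2\bigr)
 \leq\sum_\pm\bigl(\abs{p^\pm}+\abs{q^\pm}-2\bigr),
\]
so one of the two edges is balanced.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose that $L<R/2$, and take $\Omega$ and $P$ from
Lemma~\ref{lem:reduction}. By Proposition~\ref{prop:short}, the Delaunay
triangle $T_0$ containing the origin has a side shorter than $1/4$. Its other
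two sides, oriented counterclockwise, form a frame with $\alpha<1/8$ and
$\alpha'=0$. The sum of their defects is the angle subtended by the short side,
which is at most $1/4$. So Lemma~\ref{lem:frame} applies.

Given a frame to which the lemma applies, choose a balanced edge of it, and let
$T$ be the Delaunay triangle on the right of that edge. Then $T$ is central.
The balanced edge has length at least $2$, so by
Proposition~\ref{prop:short} the third vertex of $T$ lies within $1/4$ of one
of its endpoints. Replace that endpoint by the third vertex.

The new edge has $T$ on its left, and also the origin. Indeed, seen from the
endpoint that was kept, the origin and the new vertex lie on opposite sides of
the old edge, each at an acute angle to it. The replacement increases one of
$\alpha,\alpha'$ by at most $1/8$ and leaves the other unchanged. It increases
$\psi^++\psi^-$ by at most $1/4$. Hence Lemma~\ref{lem:frame} applies again,
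and the process never stops.

One of the two edges is therefore replaced infinitely often. This gives central
triangles $T_0,T_1,T_2,\ldots$ such that $T_j$ and $T_{j+1}$ share an edge,
with the origin on the same side of it as $T_j$. We finish with the usual
acyclicity argument for Delaunay triangulations~\cite{Edelsbrunner}. Let
$\pi_j(z)=\abs{z-c_j}^2-\varrho_j^2$ be the power of $z$ with respect to the
circumcircle of $T_j$. The affine function $\pi_{j+1}-\pi_j$ vanishes on the
common edge and is positive at the third vertex of $T_j$. Hence
$\pi_{j+1}(0)>\pi_j(0)$, and the $T_j$ are distinct. But by
Lemma~\ref{lem:central} their vertices lie in the finite set
$P\cap\{\abs z\leq\sqrt2\}$. This contradiction proves $L\geq R/2=3\sqrt2/8$.
\end{proof}

\section{An upper bound for the locally univalent constant}\label{sec:upper}

We shear a single lifted row of triangles in Rademacher's example. This
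deformation, and the way of finding a centre where its first variation is
non-zero, are due to Zhang~\cite{Zhang}, who applied them to the
Ahlfors--Grunsky function.

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Take a triangular lattice whose triangles have circumradius $1$ and whose rows
lie on the lines $\Imag z\in\frac32\mathbb Z$. Let $f_0$ be a universal
covering of its complement by the upper half-plane $\HH$. The lattice triangles
lift to the modular tiling of $\HH$ by ideal triangles. The lifts of their
centres accumulate at every real point, and at each such centre $\tau$
Rademacher's computation~\cite{Rademacher} gives
$2\Imag\tau\,\abs{f_0'(\tau)}=1/L_0$.

Let $X\subset\HH$ be one lift of the strip $0<\Imag z<3/2$. Each component of
$\HH\setminus\overline X$ is a hyperbolic half-plane bounded by one edge of the
tiling. Let $\chi$ be the continuous function on $\HH$ that equals $\Imag f_0$
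on $X$ and is constant, equal to $0$ or $3/2$, on each of these half-planes.
For real $t$, the map $f_0+t\chi$ is a local homeomorphism with Beltrami
coefficient
\[
  \frac{it}{2-it}\,\frac{\overline{f_0'}}{f_0'}\,\mathbf 1_X .
\]
Let $h_t$ be the quasiconformal self-map of $\HH$ with this coefficient that
fixes $0,1,\infty$. Then $f_t=(f_0+t\chi)\circ h_t^{-1}$ is holomorphic and
locally univalent. By the theorem of Ahlfors and Bers~\cite{AB} on dependence
on parameters, $h_t(\tau)=\tau+tV(\tau)+o(t)$ locally uniformly. Here $V$ is
continuous on $\HH\cup\R$, real on $\R$, and satisfies
$\bar\partial V=\frac i2(\overline{f_0'}/f_0')\mathbf 1_X$ in the sense of
distributions. It follows that
\begin{equation}\label{eq:holo}
  f_0'V-\chi\quad\text{is holomorphic on }\HH .
\end{equation}

The map $f_0+t\chi$ sends each tile onto a Euclidean triangle without its
vertices. This triangle is either equilateral or a shear of an equilateral
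triangle along one side. The circumradius of the latter is even in $t$, and
hence is $1+O(t^2)$. Every point of a triangle is within the circumradius of
some vertex, and the segment to that vertex lifts to a path that leaves every
compact subset of $\HH$. An inverse branch cannot be continued to the end of
this segment. Thus $r(f_t)\leq1+O(t^2)$.

At a centre $\tau\notin X$,
\[
 2\Imag h_t(\tau)\,\abs{f_t'(h_t(\tau))}=\frac{1+t\,\omega(\tau)+o(t)}{L_0},
 \qquad\omega=\frac{\Imag V}{\Imag\tau}-\Real V' .
\]
If $\omega(\tau)\neq0$, we normalize $f_t$ at $h_t(\tau)$ and take $t$ small
with $t\omega(\tau)>0$. This gives $\Binf<L_0$.

Suppose instead that $\omega$ vanishes at all centres outside $X$. On each
complementary half-plane, $V$ is holomorphic and extends across the real
boundary arc by reflection. Taylor's formula gives
$\omega(\xi+i\eta)=\frac13\eta^2V'''(\xi)+O(\eta^4)$ near that arc. Since the
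centres accumulate at each of its points, $V'''=0$. So $V$ is a real polynomial
of degree at most $2$ on each half-plane. Let $V_0$ and $V_1$ be these
polynomials for a half-plane with $\chi=0$ and one with $\chi=3/2$.
By~\eqref{eq:holo} and the identity theorem, $f_0'(V_1-V_0)=3/2$ on $\HH$. Up
to an affine map, $f_0$ is then a M\"obius transformation or the logarithm of
one, and hence univalent. This is impossible, since it covers a domain that is
not simply connected.
\end{proof}

\section{Numerical input and present limitations}

Apart from evaluations of elementary functions, the proof of
Theorem~\ref{thm:main} uses Tables~\ref{tab:M} and~\ref{tab:Y} and the three
values of $\Lambda$ in Lemma~\ref{lem:lens}. Each is a one-dimensional integral
of an explicit function. They were evaluated by power series, standard values
of Bessel functions, quadrature and interpolation, and not by interval
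arithmetic. No stored certificate is involved.

Whether $L=L_0$ remains open, and Proposition~\ref{prop:mean} in its present
form cannot decide it. For an equilateral triangle centred at the origin it
gives no contradiction once $M_0(\rho)<1$, that is, for $\rho$ larger than
about $1.078$, whereas $2L_0=1.0865\ldots$.

Proposition~\ref{prop:pair} uses the plane in an essential way. Its comparison
function extends around the two omitted values, and on a general unbranched
surface other boundary points can obstruct this. For that reason
Theorem~\ref{thm:main} is stated for $L$ only. Together with~\cite{Wikstrom},
the present bounds are
\[
  0.51<\Binf<L_0,\qquad 0.5303<L\leq L_0 .
\]

\end{document}
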